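\documentclass[11pt]{amsart}
\usepackage{a4wide, amsmath, amsthm, amssymb, hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\RP{\mathbb{RP}}
\def\Fuk{\mathcal{F}}
\def\CO{\mathcal{CO}}
\def\OC{\mathcal{OC}}
\def\Gr{\operatorname{Gr}}
\def\QH{\operatorname{QH}}
\def\HF{\operatorname{HF}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\odd{\mathrm{odd}}

\begin{document}

\title{Fukaya category of Fano threefolds: tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which Lagrangians support nonzero objects in the semisimple summands of the
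Fukaya category over $\C$ of a simply connected monotone symplectic six-manifold. We show that they are either
flat manifolds or connected sums of spherical space forms and copies of $S^1\times S^2$. Only flat
manifolds occur when the summand is labelled by a simple eigenvalue that lies in no cyclotomic field.
For $\PP^3$ we prove that every closed orientable monotone Lagrangian whose Floer cohomology is nonzero, for
a complex local system of any finite rank, is a torus. The proofs compare Floer cohomology with
extensions of local systems, and use algebraic curves in the singular fibers of the Landau-Ginzburg mirror.
\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section*{Introduction}

Lagrangian tori have a special role in mirror symmetry for a Fano manifold $X$. In the picture
of Auroux \cite{Au}, a point of the \textit{Landau-Ginzburg mirror} is a Lagrangian torus with a
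rank one local system, and the \textit{superpotential} $W$ counts the holomorphic disks of Maslov
index 2 that it bounds. The definition of the monotone Fukaya category gives tori no such privilege: any closed
monotone spin Lagrangian is allowed. In the form described by Sheridan \cite{Sh}, this category
has a \textit{spectral decomposition}
$$\Fuk(X)=\bigoplus_\lambda\Fuk_\lambda(X)$$
indexed by the eigenvalues of $c_1\star$ on the quantum cohomology $\QH(X)$.
\par
Much work has gone into showing that tori are \textit{sufficient} to generate a summand.
The model case is the Clifford torus in $\PP^n$, whose Floer cohomology was computed by Cho \cite{Ch}.
Castronovo \cite{Ca} proved that the Gelfand-Cetlin torus split-generates the summands of maximum
modulus for every Grassmannian $\Gr(k,n)$, and all summands when $n$ is prime. See \cite{CGSS} for further Grassmannians
and \cite{BP} for the quadric threefold. Some summands with $\lambda=0$ are generated by other Lagrangians, such as the
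sphere in a quadric \cite{Sm} or $S^1\times S^3\subset\Gr(2,4)$ \cite{NU}, and gradings can prevent tori from reaching such summands \cite{GQ}.
\par
This article asks when tori are \textit{necessary}. An equivalence of split-closed categories does not answer this
question. When $\lambda$ is a simple eigenvalue every nonzero object is a split-generator, and the
resulting category remembers nothing about the Lagrangian one started from. The answer also depends on the coefficients.
In $\PP^3=\Gr(1,4)$, the real locus $\RP^3$ has nonzero Floer cohomology in characteristic 2, and
Evans-Lekili \cite{EL} found that the Chiang Lagrangian, a quotient of $S^3$ by a group of order 12, has nonzero
Floer cohomology in characteristic 5. We will see that nothing similar happens over $\C$.
\par
Several restrictions on Lagrangian 3-manifolds are known. For $\C^3$ see Fukaya \cite{Fu},
Damian \cite{Da2} and Evans-K\k{e}dra \cite{EK}. For Lagrangians with vanishing Floer cohomology see Charette \cite{Cha}.
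The work closest to ours concerns monotone Lagrangians in $\PP^3$. Konstantinov-Smith \cite{KS} showed that minimal Maslov
number 4 forces $\RP^3$. Konstantinov \cite{Ko2} showed that minimal Maslov number 2 leaves
spherical space forms, two flat manifolds, and circle bundles over orientable surfaces as candidates.
\par
We now fix the language for the main theorems. Let $X$ be a closed, simply connected, monotone symplectic manifold of
real dimension six, for example a Fano threefold. A \textit{brane} of $\Fuk_\lambda(X)$ is a pair $(L,E)$, where $L$ is a
closed connected oriented monotone Lagrangian with a spin structure, and $E$ is a complex local system of finite
rank on which the count of Maslov 2 disks acts as the scalar $\lambda$. The brane is \textit{nonzero} if its Floer
cohomology $\HF(E,E)$ is nonzero. We write $\QH_\lambda(X)$ for the generalized eigenspace of $\lambda$, and
call $\lambda$ \textit{simple} if this is one-dimensional. A manifold is \textit{flat} if it admits a flat metric.

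\begin{theorem}\label{IntroThm1}
Assume that $\QH_\lambda(X)$ is semisimple, and let $(L,E)$ be a nonzero brane of $\Fuk_\lambda(X)$. Then
$L$ is flat, or it is a connected sum of spherical space forms and copies of $S^1\times S^2$.
In the second case, if $E$ is irreducible then one of the following holds:
\begin{enumerate}
\item $\dim\HF(E,E)=2$;
\item $\dim\HF(E,E)=4$, the eigenvalue $\lambda$ is not simple, and $L$ is $S^1\times S^2$ or $\RP^3\#\RP^3$.
\end{enumerate}
\end{theorem}

All three alternatives occur. Examples are the Clifford torus in $\PP^3$, the sphere in the quadric $Q^3$,
and the product of an equator with the antidiagonal in $\PP^1\times(\PP^1\times\PP^1)$.
\par
The proof starts from an observation of Damian \cite{Da, Da2}: Maslov 2 disks define a central element $w$ of
the group ring of $\pi=\pi_1(L)$. We construct a multiplicative map
$$\varphi:\Ext^*_{\C[\pi]/(w-\lambda)}(E,E)\to\HF(E,E)$$
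whose image contains a subspace of codimension at most one in the odd part of the target. The target is semisimple by the
Cardy relation. On the other hand, the structure of 3-manifold groups shows that most extension classes are nilpotent unless $L$
is flat. These ingredients are prepared in Sections \ref{Section1}, \ref{Section2} and \ref{Section3}.
\par
The same analysis shows that the arithmetic of the eigenvalue controls the topology of the Lagrangian.

\begin{theorem}\label{IntroThm2}
If $\lambda$ is a simple eigenvalue that lies in no cyclotomic field, then every nonzero brane of $\Fuk_\lambda(X)$ is
supported on a flat manifold. This applies to all eigenvalues of the Fano threefolds $Q^3$, $V_5$ and $V_{22}$,
except $\lambda=0$ for $Q^3$ and $\lambda=-4$ for $V_{22}$.
\end{theorem}

Homological mirror symmetry predicts that no summand $\Fuk_\lambda(X)$ labelled by an eigenvalue is zero. For an eigenvalue as above, it
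therefore implies that $X$ contains a monotone Lagrangian finitely covered by a torus.
\par
The eigenvalues of $\PP^3$ are $\pm4$ and $\pm4i$, so Theorem \ref{IntroThm2} says nothing there. In Section \ref{Section4} we
use the global geometry of the mirror instead. A brane with two-dimensional Floer cohomology would produce an algebraic curve in a singular fiber of $W$ that passes smoothly
through the node. The lattice of the mirror quartic K3 surface forbids such a curve. Flat manifolds other than the torus
are then excluded by the Maslov class and by Floer cohomology in characteristic 3.

\begin{theorem}\label{IntroThm3}
Let $L\subset\PP^3$ be a closed connected orientable monotone Lagrangian. If $L$ supports a nonzero brane
over $\C$, of any rank, then $L$ is diffeomorphic to $T^3$. Every nonzero brane with irreducible local system
is isomorphic in $\Fuk(\PP^3)$ to the Clifford torus with one of its four critical local systems.
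\end{theorem}

The last statement cannot be improved to a Hamiltonian isotopy, because of the exotic tori of \cite{CHW}.
The method is specific to dimension three, where the odd cohomology of $L$ consists of $H^1$ and the top class.
We do not know whether the analogue of Theorem \ref{IntroThm3} holds for $\PP^n$ with $n\geq4$, or for the maximum modulus
summands of other Grassmannians. We also do not address the existence of generators for general Fano manifolds.

\section*{Setup}

Throughout, $X$ is as in the Introduction, and quantum cohomology is taken with Novikov parameter equal to 1.
Lagrangians are closed, connected, oriented and monotone, and come with a spin structure; every orientable 3-manifold has one.
The coefficient field $\F$ is $\C$, except in Proposition \ref{PropFlat}, where we also use $\overline{\F}_3$.
\par
We identify local systems on $L$ with modules over $\F[\pi]$, where $\pi=\pi_1(L)$. Let $n_\gamma$ be the signed number of Maslov 2 disks
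through a generic base point whose boundary represents $\gamma\in\pi$. Moving the base point around
a loop shows that $n_\gamma$ depends only on the conjugacy class of $\gamma$. Thus the finite sum
$$w=\sum_{\gamma\in\pi}n_\gamma\,\gamma\in\Z[\pi]$$
is central, and every $\gamma$ in its support has a finite conjugacy class \cite{Da, Ko}. A brane of $\Fuk_\lambda(X)$ is
a pair $(L,E)$ with $E$ finite-dimensional and $(w-\lambda)E=0$. By Schur's lemma, every irreducible local system of finite rank defines
a brane for some $\lambda$.
\par
We use four standard results of monotone Floer theory. Some of the references state them
for rank one local systems, or modulo 2. The general versions use the same oriented moduli spaces, weighted by
parallel transport along boundary arcs and by the trace of the holonomy around closed boundary circles; see
\cite{Ab2, Ko} for local systems and \cite{BC2, Za} for orientations.

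\begin{theorem}\label{Fact1}(Oh \cite{Oh}, Biran-Cornea \cite{BC, BC2}, Konstantinov \cite{Ko})
Let $(L,E)$ be a brane of $\Fuk_\lambda(X)$, and choose generic pearl data whose Morse function has a single minimum.
For any $\F[\pi]$-module $M$, possibly of infinite rank, consider the sum over critical points
$$C^*(E,M)=\bigoplus_p\Hom(E_p,M_p)\quad ,$$
graded by Morse index. It has an operator $d=d_0+d_1+d_2$, natural in $M$, with $d_j$ of degree $1-2j$, and the following hold.
\begin{enumerate}
\item $d_0$ is the Morse differential computing $H^*(L;\Hom(E,M))$, and $d^2$ is the action of $\pm(w-\lambda)$ through $M$.
\item If $(w-\lambda)M=0$, the $\Z/2$-graded cohomology $\HF(E,M)$ of $d$ is a right module over $\HF(E,E)$, by
a chain map that is natural in $M$. For $M$ of finite rank this is Floer cohomology with its product.
The unit is the identity of $E$ at the minimum.
\item The product of cochains of degrees $i$ and $j$ has components of degree at most $i+j$, and the
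component of degree $i+j$ induces the cup product.
\item The entries of $d$ are finite integral combinations of parallel transports. In particular the construction
works for local systems over a commutative ring, and commutes with base change.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Fact2}(Auroux, Kontsevich, Seidel; see \cite[Section 6]{Au} and \cite[Lemma 2.7]{Sh})
If $\operatorname{char}\F\neq2$ and $\Fuk_\lambda(X)$ contains a nonzero brane over $\F$, then $\lambda$ is an eigenvalue of $c_1\star$ on $\QH(X;\F)$.
\end{theorem}

The next statement collects the properties of the length zero closed-open and open-closed maps.

\begin{theorem}\label{Fact3}(Abouzaid \cite{Ab}, Sheridan \cite[Section 2]{Sh})
For each brane $K$ of $\Fuk_\lambda(X)$ over $\C$ there are a unital algebra map and an odd map of $\QH_\lambda(X)$-modules
$$\CO_K:\QH_\lambda(X)\to\HF(K,K)\quad ,\quad\OC_K:\HF(K,K)\to\QH_\lambda(X)\quad .$$
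Given two branes $K$ and $K'$, the following hold.
\begin{enumerate}
\item For homogeneous $a\in\HF(K',K)$ and $b\in\HF(K,K')$ one has $\OC_K(ab)=(-1)^{|a||b|}\OC_{K'}(ba)$, and the pairing
$(a,b)\mapsto\int_X\OC_K(ab)$ is perfect.
\item For $a\in\HF(K,K)$, the element $\CO_{K'}(\OC_K(a))$ is a finite sum of products $b'ab$ with
$b\in\HF(K',K)$ and $b'\in\HF(K,K')$, when $a$ is homogeneous.
\end{enumerate}
\end{theorem}

Part (1) is the weak Calabi-Yau property. Part (2) is the Cardy relation, combined with the
fact that Abouzaid's coproduct is a map of bimodules.

\begin{theorem}\label{Fact4}(Cho \cite{Ch}, Cho-Hong-Lau \cite{CHL}, Sheridan \cite[Section 4]{Sh})
Let $T\subset X$ be a monotone Lagrangian torus, with disk potential $W\in\C[y_1^{\pm1},y_2^{\pm1},y_3^{\pm1}]$, and let
$T_y$ be the rank one brane with holonomy $y$.
\begin{enumerate}
\item If $y$ is a critical point of $W$, then $\dim\HF(T_y,T_y)=8$.
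\item For any brane $K$ of $\Fuk_\lambda(X)$, the Floer complex of $K$ and $T$ with variable holonomy on $T$ is a finite free
$\Z/2$-graded module over $\C[y_1^{\pm1},y_2^{\pm1},y_3^{\pm1}]$ whose differential squares to $\pm(W-\lambda)$.
Its fiber at $y\in W^{-1}(\lambda)$ computes $\HF(K,T_y)$.
\item The Clifford torus in $\PP^3$, with its standard spin structure, has
$$W=y_1+y_2+y_3+\frac{1}{y_1y_2y_3}\quad .$$
\end{enumerate}
\end{theorem}

\section{Floer algebras in semisimple summands}\label{Section1}

A finite-dimensional $\Z/2$-graded $\C$-algebra without nonzero nilpotent graded ideals is a product
of simple graded algebras. These come in two families \cite{Wa}. The first consists of the algebras $\End(V)$, with $V$ a graded vector space.
The second consists of the algebras
$$Q(m)=\operatorname{Mat}_m(\C)\otimes\C[\theta]/(\theta^2-1)\quad ,$$
where matrices are even, and $\theta$ is odd and commutes with them. Note that $\dim Q(m)=2m^2$, and that
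$Q(m)$ is spanned by odd elements and products of two odd elements.

\begin{proposition}\label{Prop1}
Assume that $\QH_\lambda(X)$ is semisimple. For any branes $K_1,\ldots,K_s$ of $\Fuk_\lambda(X)$, the algebra
$$A=\bigoplus_{i,j}\HF(K_i,K_j)$$
is a product of algebras $Q(m)$. If $\lambda$ is simple, there is at most one factor.
\end{proposition}

\begin{proof}
Let $\CO:\QH_\lambda(X)\to A$ be the sum of the maps $\CO_{K_i}$. Let $\OC:A\to\QH_\lambda(X)$ be the sum
of the maps $\OC_{K_i}$ applied to the diagonal entries, and put $t=\int_X\OC$. By Theorem \ref{Fact3}, $t$ is an odd
graded trace, the pairing $t(ab)$ is perfect, and $\CO(\OC(I))\subseteq I$ for every graded two-sided ideal $I$.
\par
Suppose $I\neq0$. Then $t(I)\neq0$, so $\OC(I)$ is a nonzero ideal of $\QH_\lambda(X)$. By semisimplicity it contains
a nonzero idempotent $e=\OC(a)$, with $a\in I$. The idempotent $\CO(e)$ lies in $I$, and it is nonzero because
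$$\OC(\CO(e)a)=e\star e=e\quad .$$
Hence $I$ is not nilpotent, and $A$ is a product of simple graded algebras. If $\lambda$ is simple, then $e$ is the unit of
$\QH_\lambda(X)$. In that case $I$ contains $\CO(e)=1$, so there is at most one factor.
\par
It remains to exclude a factor $\End(V)$. If $\epsilon\in\End(V)$ is the parity operator and $b$ is odd, then
$2b=\epsilon(\epsilon b)-(\epsilon b)\epsilon$. So the odd trace $t$ vanishes on such a factor, which contradicts perfectness.
\end{proof}

\section{Extensions of local systems}\label{Section2}

In this section $(L,E)$ is a brane of $\Fuk_\lambda(X)$ over any field $\F$. We put
$$z=w-\lambda\quad ,\quad\Lambda=\F[\pi]/(z)\quad .$$
Since $d^2=0$ on $C^*(E,E)$, the operator $d_1$ induces a differential of degree $-1$ on $H^*(L;\End E)$, which we
denote by the same symbol. Moreover, the degree 3 component of a $d$-coboundary is a $d_0$-coboundary. Taking this component therefore defines a map
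$$\tau:\HF^\odd(E,E)\to H^3(L;\End E)\quad .$$
Recall that $H^1(L;\End E)=\Ext^1_\pi(E,E)$ classifies extensions of $E$ by itself.

\begin{lemma}\label{LemmaD1}
Let $a\in H^1(L;\End E)$ be the class of $0\to E\to P\to E\to0$. Then $d_1a\in\End_\pi(E)$ is, up to sign, the map
$P/E\to E$ induced by $z$. In particular $d_1a=0$ if and only if $zP=0$. If $E$ has rank one and holonomy $\chi$, and we view $a$ as a homomorphism $\pi\to\F$, then
$$d_1a=\pm\sum_\gamma n_\gamma\,\chi(\gamma)\,a(\gamma)\quad .$$
\end{lemma}

\begin{proof}
Represent $a$ by a Morse cocycle. Its class is the image of $\operatorname{id}_E$ under the connecting map, so the
identity at the minimum has a lift $s\in C^0(E,P)$ with $d_0s=a$. For degree reasons $ds=d_0s$, and hence
$$d_1a=da=d^2s=\pm zs\quad .$$
Since $s$ is a linear section of $P\to E$, this is the first claim. In rank one, $\gamma$ acts on $P$ by
a triangular matrix with diagonal entries $\chi(\gamma)$ and off-diagonal entry $\chi(\gamma)a(\gamma)$, which gives the formula.
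\end{proof}

\begin{lemma}\label{LemmaPair}
If $a\in H^1(L;\End E)$ and $b\in H^2(L;\End E)$ satisfy $d_1a=0$, $d_1b=0$ and $a\cup b\neq0$, then $\dim\HF^\odd(E,E)\geq2$.
\end{lemma}

\begin{proof}
Choose Morse cocycles $a_1$ and $b_2$ representing $a$ and $b$. There are no coboundaries in degree zero, so $da_1=0$.
There is also $b_0\in C^0(E,E)$ with $d_1b_2+d_0b_0=0$, so that $d(b_2+b_0)=0$. Call $\tilde a$ and $\tilde b$ the resulting Floer classes.
By Theorem \ref{Fact1}(3) we have $\tau(\tilde a\tilde b)=a\cup b\neq0$. Thus $\tilde a\neq0$. Since $\tau(\tilde a)=0$, the
classes $\tilde a$ and $\tilde a\tilde b$ are linearly independent.
\end{proof}

We now construct the comparison map. Modules of infinite rank are needed here even when $E$ has rank one.

\begin{proposition}\label{Prop2}
There is a parity preserving linear map $\varphi:\Ext^*_\Lambda(E,E)\to\HF(E,E)$ with the following properties:
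\begin{enumerate}
\item $\varphi(\beta\alpha)=\pm\varphi(\beta)\varphi(\alpha)$ for homogeneous $\alpha$ and $\beta$;
\item in degree 3, $\tau\circ\varphi$ is the natural map
$$\Ext^3_\Lambda(E,E)\to\Ext^3_\pi(E,E)\to H^3(L;\End E)\quad ;$$
\item $\ker\tau=\varphi(\Ext^1_\Lambda(E,E))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q$ be a variable of degree 2. For a $\Lambda$-module $M$, let $T^j(M)$ be the degree $j$ cohomology of
$$C^*(E,M)\otimes\F[q]\quad\text{with differential}\quad d_0+qd_1+q^2d_2\quad .$$
This complex is an exact functor of $M$ and lives in nonnegative degrees. So $T^*$ is a cohomological $\delta$-functor, and
$T^0(M)=\Hom_\Lambda(E,M)$. By the universal property of $\Ext$, the identity in degree zero extends uniquely to a morphism of $\delta$-functors
$$\Phi:\Ext^*_\Lambda(E,-)\to T^*\quad .$$
Setting $q=1$ gives maps $\varphi:\Ext_\Lambda^*(E,M)\to\HF(E,M)$.
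\par
\textit{1)} Fix $\alpha\in\Ext^i_\Lambda(E,E)$, and let $\beta\in\Ext_\Lambda^j(E,M)$ with $M$ arbitrary. If $j=0$ then $\beta$ is a module map,
and by naturality both $\varphi(\beta\alpha)$ and $\varphi(\beta)\varphi(\alpha)$ equal $\beta_*\varphi(\alpha)$. If $j>0$, embed $M$ in an injective
$\Lambda$-module $I$. Then $\beta$ is the image of a class in $\Ext^{j-1}_\Lambda(E,I/M)$ under the connecting map. Both
expressions commute with connecting maps up to sign, so the claim follows by induction on $j$.
\par
\textit{2)} Setting $q=0$ in $\Phi$ gives a morphism of $\delta$-functors from $\Ext^*_\Lambda(E,-)$ to $H^*(L;\Hom(E,-))$ that is the identity in degree zero.
By uniqueness it is the natural map. In degree 3 it equals $\tau\circ\varphi$.
\par
\textit{3)} Classes in $\varphi(\Ext^1_\Lambda(E,E))$ are represented in degree 1, so they lie in $\ker\tau$. Conversely, after subtracting a coboundary, a class in $\ker\tau$ is represented
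by some $a\in C^1(E,E)$ with $d_0a=0$ and $d_1a=0$. By Lemma \ref{LemmaD1}, the corresponding extension $P$ is a $\Lambda$-module.
Its image under $\varphi$ is the connecting image of the unit. This is the class of $ds=a$, with $s$ as in the proof of that lemma.
\end{proof}

We will also need the following vanishing criterion.

\begin{lemma}\label{LemmaVanish}
If $P$ is an $\F[\pi]$-module on which $z$ has kernel equal to its image, then $\HF(E,zP)=0$.
\end{lemma}

\begin{proof}
A cocycle of $C^*(E,zP)$ has the form $zs$, with $s\in C^*(E,P)$. Since $z\,ds=d(zs)=0$, the cochain $ds$ lies in
$C^*(E,zP)$. Its differential is $d^2s=\pm zs$.
\end{proof}

\section{Three-manifold groups}\label{Section3}

In this section $\F=\C$, and $(L,E)$ is a nonzero brane of $\Fuk_\lambda(X)$ with $E$ irreducible. We assume that $\pi$ is infinite
and that $L$ is not flat. Our references for 3-manifolds are \cite{Sc} and \cite{AFW}. By geometrization,
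each prime factor of $L$ is a spherical space form, $S^1\times S^2$, or aspherical.

\begin{lemma}\label{LemmaGroups}
There is a normal subgroup $N\subset\pi$ containing the support of $w$, with quotient $G=\pi/N$, such that one of the following holds:
\begin{enumerate}
\item[(a)] $N$ is trivial and $z=0$;
\item[(b)] $L$ is $S^1\times S^2$ or $\RP^3\#\RP^3$, and $N=\langle x\rangle$ is the infinite cyclic subgroup of index 1 or 2 respectively;
\item[(c)] $L$ is aspherical, $N=\langle x\rangle$ is infinite cyclic, and $G$ contains the fundamental group of a closed aspherical surface with finite index.
\end{enumerate}
In cases (b) and (c) we have $w=f(x)$ for a nonconstant $f\in\Z[x^{\pm1}]$. In all cases the trivial $\C[G]$-module has a projective resolution of length at most 3.
\end{lemma}

\begin{proof}
If $w$ is a multiple of the identity then $w=\lambda$, and we are in case (a). Here $G=\pi$ is a free product of finite groups,
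infinite cyclic groups and groups of aspherical 3-manifolds. Its cohomological dimension over $\C$ is therefore at most 3.
\par
Otherwise $\pi$ has a nontrivial element with finite conjugacy class. The only nontrivial free product with such an element is $\Z/2*\Z/2$.
So $L$ is $\RP^3\#\RP^3$, $S^1\times S^2$, or aspherical. In the first two cases the elements with finite conjugacy class form the subgroup described in (b), and $G$ is finite.
\par
If $L$ is aspherical, then $\pi$ is torsion free and has a finite index subgroup with nontrivial center. By the Seifert fiber space
theorem \cite{CJ, Ga} a finite cover of $L$ is Seifert fibered, and then so is $L$ \cite[Section 2.5]{AFW}. Since $L$ is not flat, its geometry is
$\mathbb{H}^2\times\mathbb{R}$, $\widetilde{SL}_2$ or Nil. Let $N$ be generated by a regular fiber. Then $G$ is a discrete cocompact group of
isometries of the hyperbolic or Euclidean plane. It contains a surface group with finite index, and has cohomological dimension 2 over $\C$.
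\par
It remains to see that an element $\gamma$ with finite conjugacy class lies in $N$. Its image in $G$ commutes with a finite index subgroup.
In the hyperbolic case this image is therefore trivial. In the Nil case it is a translation. Lifts of two independent translations do not commute in a Nil lattice,
so the image is again trivial.
\end{proof}

Put $R=\C[N]/(z)$, which is $\C$ in case (a). The algebra $\Lambda$ is free as a left and as a right $R$-module. For any $R$-module $U$ we have
$\Lambda\otimes_RU=\Ind_N^\pi U$, and therefore
\begin{equation}\label{EqShapiro}
\Ext^*_\Lambda(\Ind_N^\pi U,E)=\Ext^*_R(U,E)\quad .
\end{equation}
If $V$ is a $\C[G]$-module, then $V\otimes E$ with the diagonal action is a $\Lambda$-module, and $\C[G]\otimes E\cong\Ind_N^\pi E$.
Tensoring the resolution of Lemma \ref{LemmaGroups} with $E$ gives an exact sequence of $\Lambda$-modules
\begin{equation}\label{EqResolution}
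0\to M_3\to M_2\to M_1\to M_0\to E\to0\quad ,
\end{equation}
in which each $M_i$ is a summand of a direct sum of copies of $\Ind_N^\pi E$. We consider the graded two-sided ideal
$$J=\ker\left(\Ext^*_\Lambda(E,E)\to\Ext^*_R(E,E)\right)\quad .$$

\begin{proposition}\label{Prop3}
The following properties hold:
\begin{enumerate}
\item Any product of four elements of $J$ is zero.
\item $J\cap\Ext^1_\Lambda(E,E)$ has codimension 0 in $\Ext^1_\Lambda(E,E)$ in case (a), and codimension at most 1 in cases (b) and (c).
\item In cases (b) and (c), $x$ acts diagonalizably on $E$, and its eigenvalues are multiple roots of $f-\lambda$.
\item If $L$ has an aspherical prime factor, then some $\alpha\in J\cap\Ext^3_\Lambda(E,E)$ has nonzero image in $H^3(L;\End E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{1)} This is an instance of the ghost lemma \cite{Ke}. Work in the derived category of $\Lambda$. By (\ref{EqShapiro}), composing with an element of $J$
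kills every morphism from a shift of some $M_i$ to $E$. Suppose an object is an iterated extension of $j$ such shifts. By induction on $j$ and the long exact sequence
of a triangle, a product of $j$ elements of $J$ kills every morphism from this object to a shift of $E$. By (\ref{EqResolution}) this applies with $j=4$ to the identity of $E$.
\par
\textit{2)} In case (a) we have $\Ext^1_R(E,E)=0$. In the other cases $x$ acts diagonalizably on $E$, because the span of its eigenvectors is $\pi$-invariant.
Let $\epsilon:\pi\to\{\pm1\}$ describe the conjugation action on $N$. The group $\Ext^1_R(E,E)$ injects into
$$H^1(N;\End E)=\End_N(E)\otimes\epsilon\quad .$$
Classes restricted from $\pi$ are $\pi$-invariant, so they lie in $\Hom_\pi(E,E\otimes\epsilon)$. By Schur's lemma this space has dimension at most 1.
\par
\textit{3)} Let $\xi$ be an eigenvalue of $x$. Since $\pi$ permutes the eigenspaces transitively, the only other possible eigenvalue is $\xi^{-1}$. If it occurs and differs from $\xi$, then $x$ is conjugate
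to $x^{-1}$, and $f(x)=f(x^{-1})$. So all eigenvalues are roots of $f-\lambda$ of the same multiplicity.
\par
Suppose this multiplicity is one. List the eigenvalues $\xi_i$ with repetitions, and put
$$U=\bigoplus_i\C[x]/(x-\xi_i)^2\quad .$$
On $U$ the kernel of $z$ equals its image, and this is isomorphic to $E$ as an $N$-module. Apply Lemma \ref{LemmaVanish} to direct sums of copies of $\Ind_N^\pi U$.
We get $\HF(E,M_i)=0$ for all $i$. The long exact sequences associated with (\ref{EqResolution}) then give $\HF(E,E)=0$, a contradiction.
\par
\textit{4)} Suppose first that we are in case (a), so that $\Lambda=\C[\pi]$ and $J$ contains all classes of positive degree. Collapsing the other prime factors gives a degree one map
from $L$ to an aspherical manifold, and this map factors through $B\pi$ up to homotopy. Hence some $a\in H^3(\pi;\C)$ is nonzero on $[L]$, and we take $\alpha=a\otimes\operatorname{id}_E$.
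\par
Otherwise we are in case (c). Put $M=\C[G]\otimes E$. Since $G$ is virtually a surface group, there is a nonzero class $b\in H^2(G;\C[G])$.
The exact functor $-\otimes E$ sends it to a class
$$\beta\in\Ext^2_\Lambda(E,M)\quad .$$
The restriction of $\beta$ to $R$ is zero, because an extension representing $b$ splits as a sequence of vector spaces.
\par
We claim that the image of $\beta$ in $\Ext^2_\pi(E,M)=H^2(\pi;\C[G]\otimes\End E)$ is nonzero. The coefficients contain $\C[G]$ as a direct summand, and the image of $\beta$ is the inflation
of $b$ to $H^2(\pi;\C[G])$. The kernel of inflation is a quotient of
$$H^1(N;\C[G])^G=(\C[G]\otimes\epsilon)^G\quad .$$
This vanishes because $G$ is infinite, which proves the claim.
\par
Now $L$ is aspherical, and $\Hom(M,E)$ is the linear dual of $\Hom(E,M)$. By Poincar\'e duality there is $\eta\in\Ext^1_\pi(M,E)$ such that $\eta\beta\neq0$ in $H^3(L;\End E)$.
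By part (3), every extension of $E$ by $E$ over $\C[N]$ is annihilated by $z$. Therefore
$$\Ext^1_\Lambda(M,E)=\Ext^1_R(E,E)=\Ext^1_N(E,E)=\Ext^1_\pi(M,E)\quad ,$$
and $\eta$ is defined over $\Lambda$. The class $\alpha=\eta\beta$ lies in $J$, since $\beta$ restricts to zero.
\end{proof}

The next lemma gives more information in case (b).

\begin{lemma}\label{LemmaCyclic}
In case (b), if $x$ has an eigenvalue $\xi\neq\pm1$ on $E$, then $\dim\HF^\odd(E,E)\geq2$.
\end{lemma}

\begin{proof}
For $t\in\C^\times\setminus\{\pm1\}$ let $\C_t$ be the character of $N$ with $x\mapsto t$, and put $E_t=\Ind_N^\pi\C_t$. This module is irreducible, $w$ acts on it as $f(t)$, and $E\cong E_\xi$.
The cover of $L$ corresponding to $N$ is $S^1\times S^2$, so
$$H^*(L;\End E_t)=H^*(S^1\times S^2;\Hom(\C_t,E_t))=H^*(S^1\times S^2;\C)\quad .$$
For the last equality, note that the second summand of $\Hom(\C_t,E_t)$, if present, has holonomy $t^{-2}\neq1$ and is acyclic.
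\par
The complexes $C^*(E_t,E_t)$ are the fibers of one finite free complex over the principal ideal domain $\C[t^{\pm1},(t^2-1)^{-1}]$. The $d_0$-cohomology of every fiber is one-dimensional
in each degree. So the cohomology modules $H^0,\ldots,H^3$ are free of rank one and commute with specialization. Consider the maps
$$H^2\xrightarrow{\;d_1\;}H^1\xrightarrow{\;d_1\;}H^0\quad ,$$
whose composition is zero. The fiber of $H^1$ at $t$ is generated by the extension $\Ind_N^\pi\C[x]/(x-t)^2$. By Lemma \ref{LemmaD1}, the second map vanishes at $t$ exactly when $f'(t)=0$.
As $f$ is nonconstant, the second map is injective, and the first map is identically zero.
\par
At $t=\xi$ both maps vanish, by Proposition \ref{Prop3}(3). Generators of $H^1(L;\End E)$ and $H^2(L;\End E)$ have nonzero product by Poincar\'e duality, so Lemma \ref{LemmaPair} applies.
\end{proof}

\section{The mirror of projective space}\label{Section4}

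A torus can be used to test another brane with all of its local systems at once. The outcome is a matrix factorization with
algebraic entries, and this gives more information than the formal neighborhood of a critical point.

\begin{proposition}\label{Prop4}
Let $\lambda$ be a simple eigenvalue, and let $T\subset X$ be a monotone torus whose potential $W$ has a nondegenerate critical point $p$ with $W(p)=\lambda$.
If $\Fuk_\lambda(X)$ contains a brane $K$ with $\dim\HF(K,K)=2$, then the surface $W^{-1}(\lambda)$ contains an algebraic curve that passes through $p$ and is smooth at $p$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{Prop1} to the pair $K$, $T_p$. We obtain an algebra $Q(m)$, in which the units of the two branes are complementary idempotents of $\operatorname{Mat}_m(\C)$.
The two Floer algebras have dimensions 2 and 8, so these idempotents have ranks 1 and 2. It follows that $\HF(K,T_p)$ has dimension 2 in each parity.
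\par
Let $\mathcal{O}$ be the algebraic local ring of $(\C^\times)^3$ at $p$, with maximal ideal $\mathfrak{m}$. Theorem \ref{Fact4}(2) gives a matrix factorization of $\pm(W-\lambda)$ over $\mathcal{O}$.
Whenever an entry is a unit, row and column operations split off a factorization of size one with acyclic fiber at $p$. We may therefore assume that all
entries lie in $\mathfrak{m}$. The differential of the fiber at $p$ is then zero, so the factorization consists of two $2\times2$ matrices. A diagonal entry of their product gives
$$W-\lambda=aa'+bb'\quad\text{with}\quad a,a',b,b'\in\mathfrak{m}\quad .$$
If the linear parts of $a$ and $b$ were dependent, the quadratic part of $W-\lambda$ would be a product of two linear forms. This is impossible, because it has rank 3.
Hence $a=b=0$ defines an algebraic curve that is smooth at $p$, and near $p$ it lies in $W^{-1}(\lambda)$.
\end{proof}

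For the Clifford torus, the critical points of $W$ are $(\zeta,\zeta,\zeta)$ with $\zeta^4=1$. They are nondegenerate, and the critical values $4\zeta$ are
the four simple eigenvalues of $c_1\star$ on $\QH(\PP^3)$.

\begin{lemma}\label{LemmaK3}
Let $W$ be the potential of the Clifford torus. No algebraic curve in $W^{-1}(4\zeta)$ passes through $(\zeta,\zeta,\zeta)$ and is smooth there.
\end{lemma}

\begin{proof}
Since $W(\zeta y)=\zeta W(y)$, we may take $\zeta=1$ and $p=(1,1,1)$. The substitution $y_i=u_i^4/(u_0u_1u_2u_3)$ identifies $W^{-1}(4\psi)$ with an open subset of the \textit{mirror quartic}
$$\{\,u_0^4+u_1^4+u_2^4+u_3^4=4\psi\,u_0u_1u_2u_3\,\}\,/\,(\Z/4)^2\quad .$$
These surfaces have six $A_3$ points on the boundary $u_0u_1u_2u_3=0$, which can be resolved simultaneously. When $\psi=1$ there is one more singular point, the node $p$.
For $\psi^4\neq1$ the resolution is a K3 surface. Its boundary curves span a lattice $B$ of rank 19, whose orthogonal complement in the integral second cohomology is
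\begin{equation}\label{EqLattice}
B^\perp\cong U\oplus\langle4\rangle\quad ,
\end{equation}
where $U$ is the hyperbolic plane. This is due to Dolgachev \cite[Theorem 8.2]{Do}; see also \cite[Example 3.10]{SS}.
\par
Let $S$ be the minimal resolution for $\psi=1$, and let $\delta\subset S$ be the exceptional curve over $p$. After a double cover of the $\psi$-line, $S$ is a fiber of a smooth family
containing the nearby K3 surfaces \cite{At}, and the boundary curves move in this family. So (\ref{EqLattice}) also holds in $H^2(S;\Z)$. We have $\delta\in B^\perp$ and $\delta^2=-2$.
A complex K3 surface has Picard rank at most 20, and therefore
$$\operatorname{Pic}(S)\otimes\Q=(B\otimes\Q)\oplus\Q\delta\quad .$$
Suppose that a curve as in the statement exists. The strict transform $C$ of its closure satisfies $C\cdot\delta=1$, so that $C+\delta/2\in B\otimes\Q$. For every $v\in B^\perp$ this gives
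$$\delta\cdot v=-2\,C\cdot v\in2\Z\quad .$$
On the other hand, write $\delta=(k,l,m)$ in the standard basis of (\ref{EqLattice}). From $2kl+4m^2=-2$ we see that $k$ and $l$ are odd. They are the
products of $\delta$ with the two basis vectors of $U$, a contradiction.
\end{proof}

We now turn to flat Lagrangians. The reduction to two candidates in the first step below agrees with the result of
Konstantinov \cite{Ko2} mentioned in the Introduction. The second step removes the remaining one.

\begin{proposition}\label{PropFlat}
If $L\subset\PP^3$ is a flat monotone Lagrangian with $w\neq0$, then $L$ is a torus.
\end{proposition}

\begin{proof}
There are six closed orientable flat 3-manifolds. They are distinguished by their holonomy groups, which are $1$, $\Z/2$, $\Z/3$, $\Z/4$, $\Z/6$ and $(\Z/2)^2$ \cite{Sc}.
The elements of $\pi$ with finite conjugacy class are the translations, so $w$ is supported on translations.
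\par
Every loop in $L$ bounds a disk in $\PP^3$, whose Maslov index is even and well defined modulo 8. Half of this index gives a homomorphism
$$\nu:\pi\to\Z/4\quad ,$$
and $\nu=1$ on the support of $w$. In particular $\nu$ takes the value 1 on some translation.
\par
Suppose that the holonomy group has even order. The preimage in $\pi$ of a subgroup of order 2 is the group $\Z^2\rtimes\langle t\rangle$, with $t$ acting by $-1$. The translations
are generated by $\Z^2$ and $t^2$. Each element of $\Z^2$ is conjugate to its inverse, so $\nu$ is even on $\Z^2$. It is also even on $t^2$, a contradiction.
\par
It remains to exclude holonomy $\Z/3$. In this case $\pi=\Z^2\rtimes\langle t\rangle$, with $t$ acting by a rotation of order 3, and
$$H_1(L;\Z)\cong H^2(L;\Z)\cong\Z\oplus\Z/3\quad .$$
Take $\F=\overline{\F}_3$. For $s\in\F^\times$, let $\chi_s$ be the character that is trivial on $\Z^2$ and sends $t$ to $s$. We claim that the brane $(L,\chi_s)$ is nonzero for every $s$.
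\par
First, $d_1$ vanishes on $H^1(L;\F)$. To see this, use the formula of Lemma \ref{LemmaD1} for a homomorphism $a:\pi\to\F$. A translation outside $\langle t^3\rangle$ has exactly three conjugates, which contribute equal
terms to the sum. A translation in $\langle t^3\rangle$ is killed by $a$. So the sum is zero in characteristic 3.
\par
Second, the complex is obtained by specializing a complex over $\Z[s^{\pm1}]$. There $d_1$ induces a map
$$H^2(L;\Z)\otimes\Z[s^{\pm1}]\to H^1(L;\Z)\otimes\Z[s^{\pm1}]\quad .$$
The target is torsion free, so this map kills a generator of $\Z/3\subset H^2(L;\Z)$. The reduction $b\in H^2(L;\F)$ of that generator is nonzero and satisfies $d_1b=0$.
By Poincar\'e duality there is $a\in H^1(L;\F)$ with $a\cup b\neq0$, and the claim follows from Lemma \ref{LemmaPair}.
\par
By Theorem \ref{Fact2}, $\chi_s(w)$ is a root of $\lambda^4-256$ for every $s$. As a Laurent polynomial in $s$ over $\F$, it must then be a nonzero constant. But the image of $\Z^2$ in $H_1(L;\Z)$ has
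order 3, so $\nu$ vanishes on $\Z^2$. The support of $w$ is therefore disjoint from $\Z^2$, and $\chi_s(w)$ has no constant term. This is a contradiction.
\end{proof}

\section{Main theorems}\label{Section5}

We first observe that a Lagrangian supporting a nonzero brane $(L,E)$ also supports a nonzero brane with irreducible local system, in the same summand.
Indeed, suppose that every composition factor $E_i$ of $E$ has $\HF(E_i,E_i)=0$. Then $\HF(E,E_i)=0$, because it is a unital module over $\HF(E_i,E_i)$. The
long exact sequences of a composition series give $\HF(E,E)=0$. So we assume in all proofs below that $E$ is irreducible.

\begin{theorem}\label{Thm1}
Assume that $\QH_\lambda(X)$ is semisimple, and let $(L,E)$ be a nonzero brane of $\Fuk_\lambda(X)$. Then
$L$ is flat, or it is a connected sum of spherical space forms and copies of $S^1\times S^2$.
In the second case, if $E$ is irreducible then one of the following holds:
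\begin{enumerate}
\item $\dim\HF(E,E)=2$;
\item $\dim\HF(E,E)=4$, the eigenvalue $\lambda$ is not simple, and $L$ is $S^1\times S^2$ or $\RP^3\#\RP^3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that $L$ is not flat. By Proposition \ref{Prop1} we can write
$$A=\HF(E,E)=Q(m_1)\times\cdots\times Q(m_r)\quad ,\quad r\geq1\quad .$$
By Poincar\'e duality and Schur's lemma, $H^3(L;\End E)$ is one-dimensional. So Proposition \ref{Prop2}(3) says that
$\varphi(\Ext^1_\Lambda(E,E))=\ker\tau$ has codimension at most one in $A^\odd$.
\par
Suppose that $L$ has an aspherical prime factor. Then $\pi$ is infinite, and Section \ref{Section3} applies. Let $\alpha\in J$ be the class of Proposition \ref{Prop3}(4).
By Proposition \ref{Prop2}(2) we have $\tau(\varphi(\alpha))\neq0$, so the image of $\varphi$ contains all of $A^\odd$. The image is closed under products, and hence $\varphi$ is surjective.
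It follows from Proposition \ref{Prop3}(1) that $\varphi(J)$ is a nilpotent graded ideal of $A$, so it is zero. This contradicts $\varphi(\alpha)\neq0$.
We conclude that each prime factor of $L$ is a spherical space form or $S^1\times S^2$.
\par
It remains to compute $\dim A$. If $\pi$ is finite, then $\Ext^1_\Lambda(E,E)=0$. In this case $\dim A^\odd\leq1$ and $A=Q(1)$.
\par
If $\pi$ is infinite, we are in case (a) or (b) of Lemma \ref{LemmaGroups}. Put $\rho=0$ in case (a) and $\rho=1$ in case (b). By Proposition \ref{Prop3}(2), the subspace
$$V=\varphi(J\cap\Ext^1_\Lambda(E,E))\subseteq A^\odd$$
has codimension at most $\rho+1$. Let $\theta\in A$ be the sum of the odd generators of the factors $Q(m_i)$. It is invertible and commutes with every element.
So $\theta V$ is a subspace of $\prod_i\operatorname{Mat}_{m_i}(\C)$ in which any product of four elements vanishes. In a suitable basis, its projection to each factor consists of
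strictly upper triangular matrices. Therefore
$$\sum_im_i^2=\dim A^\odd\leq\sum_i\frac{m_i(m_i-1)}{2}+\rho+1\quad ,$$
or equivalently
$$\sum_i\frac{m_i(m_i+1)}{2}\leq\rho+1\leq2\quad .$$
Hence all $m_i$ are equal to 1, and $r\leq\rho+1$. If $r=1$ then $\dim A=2$. If $r=2$ then $\dim A=4$ and we are in case (b); moreover $\lambda$ is not simple, by Proposition \ref{Prop1}.
\end{proof}

\begin{theorem}\label{Thm2}
If $\lambda$ is a simple eigenvalue that lies in no cyclotomic field, then every nonzero brane of $\Fuk_\lambda(X)$ is
supported on a flat manifold. This applies to all eigenvalues of the Fano threefolds $Q^3$, $V_5$ and $V_{22}$,
except $\lambda=0$ for $Q^3$ and $\lambda=-4$ for $V_{22}$.
\end{theorem}

\begin{proof}
Let $\lambda$ be simple, and let $(L,E)$ be a nonzero brane with $L$ not flat. We show that $\lambda$ lies in a cyclotomic field. If $\pi$ is finite, this follows from
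$$\lambda=\frac{1}{\dim E}\sum_\gamma n_\gamma\operatorname{tr}(\gamma|_E)\quad .$$
If $\pi$ is infinite, then by Theorem \ref{Thm1} we are in case (a) or (b) of Lemma \ref{LemmaGroups}, and $\HF(E,E)=Q(1)$. In case (a) we have $\lambda=w\in\Z$.
In case (b), Lemma \ref{LemmaCyclic} shows that the eigenvalues of $x$ are $\pm1$, so $\lambda=f(\pm1)\in\Z$.
\par
For the last statement, the characteristic polynomials of $c_1\star$ are the following \cite{BM, JSm}:
$$\begin{array}{c|c}
Q^3&\lambda(\lambda^3-108)\\
V_5&\lambda^4-44\lambda^2-16\\
V_{22}&(\lambda+4)(\lambda^3-8\lambda^2-56\lambda-76)
\end{array}$$
The two cubics have no integer root, so they are irreducible over $\Q$. Their discriminants are negative. The roots of the quartic satisfy $\lambda^2=22\pm10\sqrt5$.
These two numbers have opposite signs, so they are not squares in $\Q(\sqrt5)$, and the quartic is irreducible.
Thus all eigenvalues are simple, and each nonlinear factor is irreducible with both real and nonreal roots. A subfield of a cyclotomic field is Galois over $\Q$, so it cannot be generated by
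a root of such a polynomial.
\end{proof}

\begin{theorem}\label{Thm3}
Let $L\subset\PP^3$ be a closed connected orientable monotone Lagrangian. If $L$ supports a nonzero brane
over $\C$, of any rank, then $L$ is diffeomorphic to $T^3$. Every nonzero brane with irreducible local system
is isomorphic in $\Fuk(\PP^3)$ to the Clifford torus with one of its four critical local systems.
\end{theorem}

\begin{proof}
Let $K=(L,E)$ be a nonzero brane of $\Fuk_\lambda(\PP^3)$ with $E$ irreducible. By Theorem \ref{Fact2} we have $\lambda=4\zeta$ with $\zeta^4=1$, and this eigenvalue is simple.
Let $T$ be the Clifford torus and $p=(\zeta,\zeta,\zeta)$. Proposition \ref{Prop4} and Lemma \ref{LemmaK3} give
$$\dim\HF(K,K)\neq2\quad .$$
By Theorem \ref{Thm1}, $L$ is flat. Since $\lambda\neq0$ we have $w\neq0$, and Proposition \ref{PropFlat} shows that $L$ is a torus.
\par
Now $\pi$ is abelian, so $E$ has rank one and $\dim\HF(K,K)\leq8$. Since $\HF(K,K)=Q(m)$ with $m\neq1$, we get $m=2$. Proposition \ref{Prop1} for the pair $K$, $T_p$
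then gives the algebra $Q(4)$, in which the units of the two branes are idempotents of rank 2 in $\operatorname{Mat}_4(\C)$. Idempotents of the same rank are equivalent. Hence there are
even classes in $\HF(K,T_p)$ and $\HF(T_p,K)$ whose products are the two units, and $K$ is isomorphic to $T_p$.
\end{proof}

\begin{remark}
Let $L\subset\PP^3$ be an orientable monotone Lagrangian that is not a torus, and fix a rank. Then $L$ supports a nonzero brane of that rank in only finitely many characteristics.
Indeed, the representations of $\pi$ of that rank on which $w$ is scalar form a scheme of finite type over $\Z$. Those with nonzero Floer cohomology form a closed subset, by Theorem \ref{Fact1}(4) and semicontinuity.
By Theorem \ref{Thm3} this subset has no complex point, so it lies over finitely many primes. The examples of $\RP^3$ and the Chiang Lagrangian show that such primes can exist.
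\end{remark}

\end{document}
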